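\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheoremstyle{athm}{}{}{\itshape}{}{\bfseries}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sy}{\mathrm{Sy}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\cores}{\mathrm{cor}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Barc}{\mathrm{Bar}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
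\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\tG}{\tilde{\Gamma}}
\newcommand{\tC}{\tilde{C}}
\newcommand{\ee}{\varepsilon}
\newcommand{\arr}{\rightarrow}
\newcommand{\se}{\subseteq}

\begin{document}

\title{The $n$-th homology of $\GL_{n-1}$ over an infinite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the map $H_n(\GL_{n-1}(F),A)\arr H_n(\GL_n(F),A)$, where $F$ is an infinite field, without inverting any prime. It is injective for all $n$ if $A$ is a field of any characteristic. It is injective for all $n$ and $A=\z$ if $F$ contains an algebraically closed field or is real closed. The integral statement is false for general $F$: if $F$ is a rational function field in sufficiently many variables over $\q(\sqrt{-3})$, then the kernel of $H_4(\GL_3(F),\z)\arr H_4(\GL_4(F),\z)$ has an element of order $3$.
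\end{abstract}

\maketitle

\section{Introduction}

The homology of the groups $\GL_n(F)$ approximates the $K$-theory of a field $F$, and Milnor $K$-theory appears at the last step of this approximation. For $F$ infinite, Suslin \cite[Thm.~3.4]{sus85} proved that $H_n(\GL_m(F),\z)$ does not depend on $m$ for $m\ge n$, and that there is an exact sequence
\begin{equation}\label{suslin}
H_n(\GL_{n-1}(F),\z)\arr H_n(\GL_n(F),\z)\arr K_n^M(F)\arr 0 .
\end{equation}
He conjectured that the kernel $N_n(F)$ of the first map is a torsion group (see \cite[4.13]{sah}).

For $n=3$ the conjecture was settled by Sah \cite{sah} and Elbaz-Vincent \cite{elb}. Mirzaii \cite[Thm.~5.4]{mir08} showed that $N_3(F)$ vanishes after inverting $2$, and that it vanishes if $F=\mathbb{R}$ or $F^\ast=F^{\ast2}$. Later he showed that $2N_3(F)=0$ \cite{mir12}. For all $n$, Galatius, Kupers and Randal-Williams \cite{gkrw} proved injectivity with coefficients in a field in which $(n-1)!$ is invertible. Building on this, Mirzaii \cite{mir22} showed that $N_n(F)=0$ if $F^\ast$ is divisible, and that $N_n(F)\otimes\z[\frac12]=0$ if $F$ is real closed. He also showed there that $N_4(F)\otimes\z[\frac16]=0$ for every $F$. These results leave the following question.

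\begin{athm}[Integral Injectivity Question.]
Is $H_n(\GL_{n-1}(F),\z)\arr H_n(\GL_n(F),\z)$ injective for every $n$ and every infinite field $F$?
\end{athm}

This article is about the primes smaller than $n$. Our main result removes the restriction on the coefficient field in \cite{mir08} and \cite{gkrw}. It also answers the question in every degree for a large class of fields, which includes the function fields of all varieties over algebraically closed fields.

\begin{athm}[Theorem \ref{main}.]
Let $F$ be an infinite field and let $n\ge1$.
\par{\rm(i)} $H_n(\GL_{n-1}(F),A)\arr H_n(\GL_n(F),A)$ is injective for every field $A$.
\par{\rm(ii)} If $F$ contains an algebraically closed field, then $H_n(\GL_{n-1}(F),\z)\arr H_n(\GL_n(F),\z)$ is injective.
\par{\rm(iii)} The conclusion of {\rm(ii)} also holds if $F$ is real closed.
\end{athm}

Some hypothesis on $F$ is needed in (ii), since in general the answer to the question is negative.

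\begin{athm}[Theorem \ref{counter}.]
Let $F=\q_3(\sqrt{-3})(t_1,\dots,t_{11})$, or let $F=\q(\sqrt{-3})(t_1,\dots,t_r)$ with $r$ sufficiently large. Then the kernel of $H_4(\GL_3(F),\z)\arr H_4(\GL_4(F),\z)$ contains an element of order $3$.
\end{athm}

We treat only fields, and not the more general rings with many units of \cite{mir08}.

The plan of the proof is as follows. A vanishing theorem from \cite{gkrw} shows that, up to products, the relative group $H_{n+1}(\GL_n,\GL_{n-1})$ is generated by syzygies of the Steinberg relations. We determine these syzygies modulo a prime. For this we adapt Rudenko's homotopy invariance theorem \cite{rud}, which has rational coefficients, and combine it with the semilocal simplices of Suslin and Voevodsky \cite{sv}. What is left over is an ideal $J_\ast(F)$ in Milnor $K$-theory modulo the prime. This ideal vanishes for the fields in (ii). The counterexample comes from an indecomposable element of $J_3(F)$, which a Steenrod operation turns into an obstruction.

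Throughout, fields called $F$ are infinite, $\GL_n=\GL_n(F)$, and $H_i(G)$ is integral homology. Block sum makes $\bigoplus_{i,n}H_i(\GL_n)$ a ring, graded commutative with respect to $i$. Stabilization is multiplication by the generator $\sigma\in H_0(\GL_1)$. We identify $F^\ast$ with $H_1(\GL_1)$, so that the product $a_1\cdots a_n\in H_n(\GL_n)$ maps to $\{a_1,\dots,a_n\}$ in \eqref{suslin}. The Pontryagin product in the homology of an abelian group is denoted by $\wedge$. For a monic irreducible $P\in F[t]$ we put $F_P=F[t]/(P)$.

\section{Milnor $K$-theory modulo a prime}\label{sec-milnor}

Fix a prime $\ell$ and put $k_\ast(R)=K_\ast^M(R)/\ell$. We use motivic cohomology as in \cite{mvw}. Thus $H^i(F,\z(j))$ is zero for $i>j$ and is $K_j^M(F)$ for $i=j$. If $\ell\ne\operatorname{char}F$, the norm residue theorem \cite{voe}, \cite{sv} says that $H^i(F,\z/\ell^s(j))$ is the Galois cohomology group $H^i(F,\mu_{\ell^s}^{\otimes j})$ for $i\le j$. We also use Milnor's split exact sequence \cite{mil}
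\begin{equation}\label{milnor}
0\arr K_n^M(F)\arr K_n^M(F(t))\overset{(\partial_P)}{\longrightarrow}\textstyle\bigoplus_PK_{n-1}^M(F_P)\arr0 .
\end{equation}

\begin{dfn}
We call $F$ {\it $\ell$-split} if it has characteristic $\ell$ or contains a primitive $\ell$-th root of unity $\zeta$. In the second case we put
\[
J_m(F)=\ker\big(k_m(F)\arr K_{m+1}^M(F),\ y\mapsto\{\zeta\}y\big).
\]
\end{dfn}

The ideal $J_\ast$ is stable under field extensions, norms and residues, and $J_0=0$. Multiplication by $\zeta\in H^0(F,\z/\ell(1))$ identifies $k_m(F)$ with $H^m(F,\z/\ell(m+1))$, and then the Bockstein map is $y\mapsto\pm\{\zeta\}y$. Hence
\begin{equation}\label{J}
J_m(F)=\operatorname{im}\big(H^m(F,\z(m+1))\arr H^m(F,\z/\ell(m+1))\big).
\end{equation}

The next lemma goes back to Suslin \cite{sus87} and Merkurjev \cite{mer88}.

\begin{lem}\label{Jzero}
If $F$ contains an algebraically closed field and $\ell\ne\operatorname{char}F$, then $J_\ast(F)=0$.
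\end{lem}
\begin{proof}
Let $m\ge1$. A class in $H^m(F,\z(m+1))$ comes from a class $u$ on a smooth variety $U$ over the algebraic closure of the prime field. Both $U$ and $u$ are defined over a number field or a finite field. So the image of $u$ in $H^m_{\text{\'et}}(U,\z_\ell(m+1))$ is fixed by an open subgroup of the Galois group. The weights of $H^m_{\text{\'et}}(U,\q_\ell)$ are at most $2m$ \cite{del}, so this image is killed by some $\ell^s$. Therefore our class modulo $\ell$ lies in the image of the connecting map
\[
H^{m-1}(F,\z/\ell^s(m+1))\arr H^m(F,\z/\ell(m+1)).
\]
This map is zero. Indeed $F$ contains all roots of unity, so the norm residue theorem shows that every class of degree $m-1$ modulo $\ell^s$ lifts modulo $\ell^{s+1}$.
\end{proof}

Let $\mathcal{O}_p$ be the semilocal ring of the algebraic simplex $\Delta_F^p$ at its vertices. These rings form a simplicial ring. For a functor $X$ from rings to abelian groups put $h_p(X)=H_p(X(\mathcal{O}_\bullet))$. The ring $\mathcal{O}_1$ is the semilocal ring of the affine line at $0$ and $1$, and
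\[
h_0(X)=X(F)/\{x(1)-x(0):x\in X(\mathcal{O}_1)\}.
\]

\begin{lem}\label{acyclic}
If $F$ is $\ell$-split and $n\ge2$, then $h_p(k_n)=0$ for all $p$.
\end{lem}
\begin{proof}
For $j\ge1$ the total complex of $\z(j)(\mathcal{O}_\bullet)$ is acyclic (see \cite[Sec.~2]{sus03} and \cite[Sec.~9]{sv}). So the same holds for $\z/\ell(j)$. For $R=\mathcal{O}_p$, the group $H^i(R,\z/\ell(n))$ is zero for $i>n$, and it is $k_n(R)$ for $i=n$ \cite{kerz}.

In characteristic $\ell$ this group is also zero for $i<n$ \cite{gl}, and the claim follows. Otherwise it is the \'etale cohomology group for $i\le n$. Then the cone of $\zeta:\z/\ell(n-1)(R)\arr\z/\ell(n)(R)$ has $k_n(R)$ as its only cohomology group, and the claim follows again.
\end{proof}

\section{Syzygies of the Steinberg relations}\label{sec-syz}

Let $V$ be an $\Fl$-vector space and let $\ee\in V$ satisfy $2\ee=0$. Let $\Sy\se V\otimes V$ be spanned by the tensors $v\otimes(v+\ee)$, and let $\Lambda(V)$ be the quotient of the tensor algebra of $V$ by the ideal generated by $\Sy$. If $\ee=0$, this is the exterior algebra. Otherwise it is $\mathbb{F}_2[\ee,v_i]/(v_i^2+\ee v_i)$, where $\ee$ and the $v_i$ form a basis of $V$.

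In both cases $\Lambda(V)$ is graded commutative. It has a basis of monomials in which no basis vector other than $\ee$ is repeated. This is a PBW basis, so $\Lambda(V)$ is Koszul. If $V=V'\oplus\Fl\pi$ with $\ee\in V'$, then $\Lambda(V)=\Lambda(V')\oplus\pi\Lambda(V')$. We denote the shuffle product by
\[
c\ast(a\otimes b)=c\otimes a\otimes b+a\otimes c\otimes b+a\otimes b\otimes c .
\]

\begin{lem}\label{Lambda}
{\rm(i)} For a subspace $W\se V$, the kernel of $W\otimes\Lambda(V)\arr\Lambda(V)$ is generated as a module by the elements $w\otimes(w+\ee)$, $w\in W$.
\par{\rm(ii)} The space $(\Sy\otimes V)\cap(V\otimes\Sy)$ is spanned by the tensors $c\ast s$ and $v\otimes(v+\ee)\otimes v$, where $c,v\in V$ and $s\in\Sy$.
\end{lem}
\begin{proof}
(i) Choose a well-ordered basis $(w_i)$ of $W$, starting with $\ee$ if $0\ne\ee\in W$. Extend it to a basis of $V$ which contains $\ee$ if $\ee\neq0$. Modulo the given elements we have $w_i\otimes w_j=-w_j\otimes w_i$ and $w_i\otimes w_i=w_i\otimes\ee$. So every element reduces to a combination of terms $w_i\otimes m$, where the monomial $m$ contains no $w_j$ with $j<i$, and contains $w_i$ only if $w_i=\ee$. These terms map to distinct basis monomials.

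(ii) If $\ee=0$, the space consists of the symmetric tensors and the claim is clear. Let $\ee\ne0$. We may assume that $V'=V/\Fl\ee$ has finite dimension $r$. The Hilbert series of $\Lambda(V)$ is $(1+t)^r/(1-t)$. By Koszulity the dimension of our space is the coefficient of $t^3$ in $(1+t)/(1-t)^r$, which is $\binom{r+2}{3}+\binom{r+1}{2}$. The span of the given tensors maps onto the symmetric tensors in $V'^{\otimes3}$. The kernel contains $\ee\ast\Sy$, which has dimension at least $\binom{r+1}{2}$. So the span is the whole space.
\end{proof}

Let $R$ be a semilocal ring with infinite residue fields. Put $V(R)=R^\ast/R^{\ast\ell}$, write $(a)$ for the class of $a$, and take $\ee=(-1)$. Let $\Lambda(R)=\Lambda(V(R))$. Let $S(R)\se\Lambda^2(R)$ be spanned by the products $(x)(1-x)$, so that $k_\ast(R)=\Lambda(R)/S(R)\Lambda(R)$.

Let $\pp(R)$ be the $\Fl$-vector space with generators $[x]$, where $x,1-x\in R^\ast$, and relations
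\begin{equation}\label{five}
\begin{gathered}
{}[x]+[1-x]=0,\qquad[x]+[1/x]=0,\\
[x]-[y]+\Big[\frac yx\Big]-\Big[\frac{1-x^{-1}}{1-y^{-1}}\Big]+\Big[\frac{1-x}{1-y}\Big]=0\qquad(x-y\in R^\ast).
\end{gathered}
\end{equation}
There is a surjection $\delta:\pp(R)\arr S(R)$, $[x]\mapsto(x)(1-x)$. We also write $[x]$ for this element of $S(R)$.

Give $\pp(R)$ degree $2$, and let $\tC(R)$ be the quotient of the graded $\Lambda(R)$-module $\pp(R)\otimes\Lambda(R)$ by the relations
\begin{equation}\label{tri}
[x]\,(-x)=0,\qquad[x]\,\delta[y]=[y]\,\delta[x].
\end{equation}
Define $C(R)$ in the same way, with $S(R)$ in place of $\pp(R)$. The map $\delta$ extends linearly to both modules, and we put
\[
\tG(R)=\ker(\tC(R)\arr\Lambda(R)),\qquad\Gamma(R)=\ker(C(R)\arr\Lambda(R)).
\]
By the second relation in \eqref{tri} these are $k_\ast(R)$-modules. Moreover $\Gamma=\tG/\tG_2k_\ast$. The complex $\tC\arr\Lambda$ is a version modulo $\ell$ of the last two terms of Goncharov's polylogarithmic complex. For the rational theory see \cite{rud} and \cite{bol}.

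Let $K$ be a field with a discrete valuation, with infinite residue field, and let $\pi\in V(K)$ be the class of a uniformizer. If $\lambda$ and $\lambda'$ involve only units, put $\spe(\lambda+\pi\lambda')=\bar\lambda$ and $\partial(\lambda+\pi\lambda')=\bar\lambda'$, where the bar denotes reduction. These maps on $\Lambda(K)$ induce the usual specialization and residue maps on $k_\ast(K)$.

On $S(K)$ we have $\partial=0$. Also $\spe[x]=[\bar x]$ if $x$ and $1-x$ are units, and $\spe[x]=0$ otherwise. So the formulas $\spe(s\lambda)=\spe(s)\spe(\lambda)$ and $\partial(s\lambda)=\spe(s)\partial(\lambda)$ respect \eqref{tri}. They define maps on $C(K)$ which commute with $\delta$.

The rule for $\spe[x]$ also defines a map on $\pp(K)$. Indeed, the first two relations in \eqref{five} say that the class of a cross-ratio is alternating, and the third is the alternating sum of the cross-ratios of five points of $\mathbb{P}^1(K)$. If one of these five terms survives specialization, we may assume that four of the points have distinct reductions. Then either all five reductions are distinct, or exactly two terms survive and these cancel.

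\begin{lem}\label{contract}
Let $F$ be $\ell$-split, and let $X=\tG_2$ or $X=\Gamma_n$ with $n\ge3$. If $X(F)\arr X(F(t))$ is surjective, then $X(F)=0$.
\end{lem}
\begin{proof}
Let $n\geq2$. The unit $1-t+at$ of $\mathcal{O}_1$ joins $1$ to $a\in F^\ast$. So $h_0$ vanishes on $V$ and on the kernel of $V^{\otimes n}\arr\Lambda^n$. The Eilenberg--Zilber theorem gives $h_1(V^{\otimes n})=0$, and hence $h_1(\Lambda^n)=0$. Linear interpolation also shows that all generators $[x]$ are equal in $h_0(\pp)$. By the five-term relation they are zero. Thus $h_0(\tC_n)=h_0(C_n)=0$.

Now use Lemma \ref{acyclic} and the exact sequence $0\arr\Gamma_n\arr C_n\arr\Lambda^n\arr k_n\arr0$, or its analogue for $\tG_2$. We get $h_0(X)=0$. So every element of $X(F)$ has the form $x(1)-x(0)$ with $x\in X(\mathcal{O}_1)$. The values $x(0)$ and $x(1)$ are specializations of the image of $x$ in $X(F(t))$. That image comes from $X(F)$, so $x(0)=x(1)$.
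\end{proof}

For the rest of this section let $K=F(t)$.

\begin{lem}\label{weight2}
If $F$ is $\ell$-split, then $\tG_2(F)=0$.
\end{lem}
\begin{proof}
Let $\pp_\z$ and $\Lambda^2_\z$ be defined like $\pp$ and $\Lambda^2$, but without reducing modulo $\ell$. The map $[x]\mapsto x\otimes(1-x)$ sends $[a]+[1/a]$ to $a\otimes(-a)$. So the kernel of $\pp_\z\arr\Lambda_\z^2$ is the image of Suslin's Bloch group. The Bloch groups of $F$ and $K$ agree \cite[Cor.~5.6]{sus91}. With \eqref{milnor} this gives an exact sequence
\[
0\arr\pp_\z(K)/\pp_\z(F)\arr\Lambda^2_\z(K)/\Lambda^2_\z(F)\arr\textstyle\bigoplus_PF_P^\ast\arr0 .
\]
The $\ell$-torsion of the last group is zero in characteristic $\ell$. Otherwise it is generated by the images of the $\ell$-torsion elements $(\zeta)(P)$. So the sequence stays exact modulo $\ell$, and $\tG_2(K)$ lies in the image of $\pp(F)$. Since $\Lambda^2(F)\arr\Lambda^2(K)$ is injective, Lemma \ref{contract} applies.
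\end{proof}

We now filter $\Gamma(K)$ in the manner of Milnor, Bass and Tate. Proposition \ref{step} below is modelled on Rudenko's argument in \cite{rud}.

Well-order the monic irreducible polynomials so that the degree is non-decreasing. Fix one of them, $P$, of degree $d$, and put $\pi=(P)$. Let $U_<\se K^\ast$ be generated by $F^\ast$ and the predecessors of $P$. Put
\[
\Lambda_<=\Lambda(U_</U_<^\ell),\qquad S_<=S(K)\cap\Lambda_<,\qquad C_<=S_<\Lambda_<\se C(K),
\]
and $\Gamma_<=\Gamma(K)\cap C_<$. Define $\Lambda_\le$, $S_\le$, $C_\le$ and $\Gamma_\le$ in the same way, with $P$ included. We write $\Gamma_{<P}$ and $\Gamma_{\le P}$ when $P$ varies.

A dimension count gives the following fact. If $i,j\ge0$ and $i+j=d-1$, then every element of $F_P^\ast$ has the form
\begin{equation}\label{thue}
\bar f/\bar g,\qquad f,g\in F[t],\quad\deg f\le i,\quad\deg g\le j .
\end{equation}

\begin{lem}\label{gens}
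The kernel of $U_<\arr F_P^\ast$ is generated by the elements $w_g=g/(g-P)$, where $g\in U_<$ is a monic polynomial of degree $d$.
\end{lem}
\begin{proof}
Let $U'$ be the quotient of $U_<$ by these elements. Let $\Sigma\se U'$ be the set of classes of non-zero polynomials of degree less than $d$. It contains the class of every polynomial of degree $d$ in $U_<$, so it generates $U'$. It maps bijectively to $F_P^\ast$. So it is enough to prove that $g\Sigma\se\Sigma$ for each non-zero polynomial $g$ of degree $e<d$. Note that this inclusion forces $g\Sigma=\Sigma$.

We use induction on $e$, the case $e=0$ being clear. Let $f\in\Sigma$. By \eqref{thue} we can write $\bar f=\bar r/\bar q$ with $\deg r\le d-e$ and $\deg q<e$. By induction $q\Sigma=\Sigma$, so $fq=r$ in $U'$. Since $\deg(rg)\le d$, we get $fg=rg/q\in q^{-1}\Sigma=\Sigma$.
\end{proof}

\begin{prp}\label{step}
There is a surjective $\Lambda(F)$-linear map $\psi_P:\tG(F_P)\arr\Gamma_\le/\Gamma_<$ of degree one such that $\partial_P\psi_P$ is the projection $\tG(F_P)\arr\Gamma(F_P)$.
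\end{prp}
\begin{proof}
Let $W$ be the kernel of $\Lambda^1_<\arr V(F_P)$. It is spanned by the $(w_g)$, and it generates the kernel of $\Lambda_<\arr\Lambda(F_P)$. Put $D=S_\le\Lambda_<$, so that $C_<\se D\se C_\le$.

Call $u\in U_<$ {\it special} if $1-u\in PU_<$. In this case $[u]\in S_\le$ and $\delta[u]\equiv(u)\pi$ modulo $\Lambda_<$. Also $[u]\,(u-1)=-[1-u]\,(u-1)=0$ by \eqref{tri}, so $[u]\pi\in D$. The elements $w_g$ are special. So are the quotients $w_{g'}/w_g$ for $g\neq g'$, because
\[
1-w_{g'}/w_g=P(g'-g)\big/\big(g(g'-P)\big).
\]

{\bf Step 1.} {\it If $c\in D$ and $\delta c\in\Lambda_<$, then $c\in C_<$.}
Any $s\in S_\le$ is congruent modulo $\Lambda_<$ to $w\pi$ for some $w\in W$, since $\partial_Ps=0$. By Lemma \ref{gens} this gives an isomorphism $S_\le/S_<\simeq W$, and $S_\le$ is spanned by $S_<$ and the $[w_g]$. Hence $D/C_<$ is a quotient of $W\otimes\Lambda_<$.

By Lemma \ref{Lambda}(i), it is enough to show that $w\otimes(w+\ee)$ vanishes in $D/C_<$ for all $w\in W$. If $w=(u)$ with $u$ special, this is the relation $[u]\,(-u)=0$. So it holds for the generators $(w_g)$ of $W$ and for their differences. By polarization it holds for all $w$.

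{\bf Step 2.} {\it There is a surjection $\phi:\tC(F_P)\arr C_\le/D$ such that $\partial_P\phi$ is the projection to $C(F_P)$.}
Call $x\in K$ {\it small} if $1-x\in U_<$ and $x=f/g$ for polynomials $f,g\in U_<$ of degree at most $d$. Applying the description of $S_\le$ to the predecessors of $P$, we see that $S_<$ is spanned by the $[x]$ with $x$ small. Since $[w_g]\pi\in D$, we also have $C_\le=D+S_<\pi\Lambda_<$. We want to put
\[
\phi([\bar x]\bar\lambda)=[x]\pi\lambda\qquad(x\text{ small},\ \lambda\in\Lambda_<).
\]
To check that this is well defined, note that if $u$ is one of the last three arguments in the five-term relation, then
\begin{equation}\label{args}
\frac{1-u}{x-y}\in\Big\{\frac1x,\ \frac1{x(1-y)},\ \frac1{1-y}\Big\}.
\end{equation}

Let $x=f/g$ be small, and let $y$ be the polynomial of degree less than $d$ with $\bar y=\bar x$. Suppose $x\ne y$. The polynomial $f-gy$ is divisible by $P$ and has degree less than $2d$, so $x-y\in PU_<$. By \eqref{args} the three elements $u$ are special. Hence $([x]-[y])\pi\in D$, and the class of $[x]\pi$ depends only on $\bar x$.

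The first two relations of \eqref{five} clearly lift to relations among small elements. For the third, lift $\bar x$ and $\bar y$ to $x=f/g$ and $y=f'/g'$, using \eqref{thue} with $i=\lfloor d/2\rfloor$. Then $fg'-f'g$ is non-zero of degree less than $d$, so $x-y\in U_<$. The last three arguments are
\[
\frac{f'g}{fg'},\qquad\frac{(f-g)f'}{(f'-g')f},\qquad\frac{(g-f)g'}{(g'-f')g},
\]
and by \eqref{args} they are small. So $\phi$ is defined on $\pp(F_P)$.

The equality $[x]\delta[w_g]=[w_g]\delta[x]$ shows that $[x]\pi W\se D$. So $\phi$ is defined on $\pp(F_P)\otimes\Lambda(F_P)$. It respects \eqref{tri}, because these relations lift to $C_<$. The stated properties of $\phi$ are now clear, as $\partial_PD=0$.

{\bf Step 3.} {\it If $\lambda\in\Lambda_<$ vanishes in $k_\ast(K)$, then $\lambda\in\delta C_<$.}
An element of $\Lambda_\le$ with zero residue at $P$ lies in $\Lambda_<+\pi W\Lambda_<$. Thus
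\begin{equation}\label{kerres}
\lambda\in\Lambda_\le,\ \partial_P\lambda=0\quad\Longrightarrow\quad\lambda\in\Lambda_<+\delta D .
\end{equation}
If $\lambda\in\Lambda_\le$ vanishes in $k_\ast(K)$, then $\partial_P\lambda\in\delta\tC(F_P)$. So $\lambda\in\Lambda_<+\delta C_\le$ by Step 2 and \eqref{kerres}. The claim follows by transfinite induction on $P$, since $k_\ast(F)\arr k_\ast(K)$ is injective.

{\bf Step 4.} By Step 1, $\Gamma_\le/\Gamma_<$ embeds in $C_\le/D$. We show that its image is $\phi(\tG(F_P))$; then we can take $\psi_P$ to be the restriction of $\phi$. If $\phi(g)$ is represented by $c\in C_\le$, then $\delta g=\partial_P\delta c$. So $c\in\Gamma_\le$ implies $g\in\tG(F_P)$. Conversely, let $\delta g=0$. By \eqref{kerres} we can change $c$ by an element of $D$ so that $\delta c\in\Lambda_<$. By Step 3 we can then change it by an element of $C_<$ so that $\delta c=0$.
\end{proof}

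\begin{thm}\label{Gamma}
{\rm(i)} If $F$ is $\ell$-split, then $\tG(F)=\Gamma(F)=0$.
\par{\rm(ii)} For any $F$, the $\Lambda(F)$-module $\Gamma(F)$ is generated in degrees less than $\ell$.
\end{thm}
\begin{proof}
(i) By Lemma \ref{weight2}, $\tG=\Gamma$ for $\ell$-split fields. We prove $\Gamma_n=0$ for all such fields by induction on $n\ge3$. We know that $\tG_{n-1}(F_P)=0$ for all $P$. By Proposition \ref{step} and transfinite induction, $\Gamma_n(F)\arr\Gamma_n(K)$ is surjective. Now apply Lemma \ref{contract}.

(ii) We may assume that $F$ is not $\ell$-split. Let $P$ be the minimal polynomial of a primitive $\ell$-th root of unity. Its degree $d$ satisfies $2\le d<\ell$. Choose the well-ordering so that all predecessors of $P$ have degree less than $d$. For a graded $\Lambda(F)$-module $X$, let $X^{(j)}$ be the submodule generated by the elements of degree at most $j$.

We claim that if $c\in\Gamma_{<P}$ and $\partial_Qc\in\Gamma(F_Q)^{(d)}$ for all $Q<P$, then $c\in\Gamma(F)+\Gamma(K)^{(d+1)}$. Suppose $c\notin\Gamma(F)$, and use induction on the least $Q$ with $c\in\Gamma_{\le Q}$. Write the class of $c$ as $\psi_Q(g)$. By hypothesis
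\[
g\in\tG(F_Q)^{(d)}+\tG_2(F_Q)k_\ast(F_Q).
\]
The $k_\ast(F)$-module $k_\ast(F_Q)$ is generated in degrees at most $\deg Q-1\le d-2$ \cite[Ch.~I, Cor.~5.3]{bt}. So $g\in\tG(F_Q)^{(d)}$, and $\psi_Q(g)$ is represented by some $c'\in(\Gamma_{\le Q})^{(d+1)}$. Residues are $\Lambda(F)$-linear, so $c'$ satisfies the hypothesis of the claim. Since $c-c'\in\Gamma_{<Q}$, the claim follows by induction.

Now let $\gamma\in\Gamma(F)$ be homogeneous, and put $c=\gamma\,(P)\in\Gamma_{\le P}$. We have $\tG(F_P)=0$ by (i), so $c\in\Gamma_{<P}$ by Proposition \ref{step}. The residues of $c$ at all $Q<P$ vanish, so the claim applies. Taking the residue at infinity gives $d\gamma\in\Gamma(F)^{(d)}$, and $d$ is prime to $\ell$.
\end{proof}

We need this result in the following form. Put $V=V(F)$, $k_\ast=k_\ast(F)$ and
\[
\St=\ker(V\otimes V\arr k_2),\qquad Y_n=\ker(\St\otimes k_{n-2}\arr V\otimes k_{n-1}).
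\]
Then $Y_3=(\St\otimes V)\cap(V\otimes\St)$. It contains the tensors
\begin{equation}\label{three}
c\ast s,\qquad a\otimes(-a)\otimes a,\qquad(-x)\otimes x\otimes(1-x),
\end{equation}
where $s\in\St$ and $a,c,x,1-x\in F^\ast$.

\begin{cor}\label{Y}
{\rm(i)} If $F$ is $\ell$-split, then $Y_3$ is spanned by the tensors \eqref{three}, and $Y_n=Y_{n-1}V$ for $n\ge4$.
\par{\rm(ii)} For any $F$, we have $Y_n=Y_{n-1}V$ for $n\ge\max\{4,\ell\}$.
\end{cor}
\begin{proof}
Let $T$ be the tensor algebra of $V$. Write $u\langle s\rangle u'$ for the element $u\otimes s\otimes u'$ of $T\otimes\St\otimes T$, and let $\Rel$ be the kernel of the product map $T\otimes\St\otimes T\arr T$. Each tensor in $Y_3$ gives an element of $\Rel_3$, namely the difference of its two expressions. Let $\Rel'\se\Rel$ be the sub-bimodule generated by the elements given by \eqref{three} and by the elements
\begin{equation}\label{koszul}
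\langle s\rangle us'-su\langle s'\rangle,\qquad s,s'\in\St,\ u\in T .
\end{equation}

Define $\kappa:T\otimes\St\otimes T\arr C(F)$ by $u\langle s\rangle u'\mapsto s\,uu'$, using $\St/\Sy=S(F)$. Modulo $T\langle\Sy\rangle T$, the element given by $c\ast s$ is $\langle s\rangle c-c\langle s\rangle$. The third tensor in \eqref{three} and the elements \eqref{koszul} then give the relations \eqref{tri} and the relations of $\Lambda(F)$. So $\ker\kappa=\Rel'+T\langle\Sy\rangle T$. Clearly $\kappa(\Rel)=\Gamma(F)$.

Next we show that $\Rel\cap T\langle\Sy\rangle T\se\Rel'$. For this we may replace $V$ by a finite-dimensional subspace containing $\ee$. Since $\Lambda(V)$ is Koszul, $V^{\otimes n}$ has a basis which contains a basis of each subspace $V^{\otimes j}\otimes\Sy\otimes V^{\otimes(n-2-j)}$ \cite[Ch.~1, Sec.~7 and Ch.~2, Sec.~4]{pp}. So the linear relations among these subspaces come from their pairwise intersections. Non-adjacent pairs give \eqref{koszul}, and adjacent pairs are covered by Lemma \ref{Lambda}(ii).

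Therefore $\Rel/\Rel'\simeq\Gamma(F)$. Taking the component in $\St\otimes V^{\otimes(n-2)}$ defines a surjection $\Rel_n\arr Y_n$. It is compatible with right multiplication by $V$, and it kills $V\Rel_{n-1}$ and the elements \eqref{koszul}. Both claims now follow from Theorem \ref{Gamma}.
\end{proof}

\section{The relative homology groups}\label{sec-rel}

Let $\bR=\bigoplus_{n\ge0}C_\ast(\GL_n)$. It is an augmented $E_\infty$-algebra in chain complexes with an extra grading by the rank $n$. Tensor products of complexes and modules are derived. The maps $\GL_n\arr1$ give an $E_\infty$-map $\bR\arr\bN=\z[\sigma]$. Put
\[
\bM=\bR/\sigma,\qquad\bH=\bN\otimes_\bR\z .
\]
The rank $n$ part $\bM_n$ computes $H_\ast(\GL_n,\GL_{n-1})$. For an augmented $E_\infty$-algebra $\mathbf{A}$ put $\Barc\,\mathbf{A}=\z\otimes_{\mathbf{A}}\z$.

We use the following theorem of Galatius, Kupers and Randal-Williams \cite[Thm.~C, Sec.~6 and Thm.~6.9]{gkrw}. {\it The homology of $(\Barc^2\bR)_n$ vanishes in degrees less than $2n$, and $\bigoplus_nH_{2n}((\Barc^2\bR)_n)$ is a divided power algebra over $\z$ on one generator of rank one.} For an argument close to the next one see \cite{rw}.

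\begin{prp}\label{slope}
$H_d(\bH_n)=0$ for $d<2n$.
\end{prp}
\begin{proof}
Say that a rank-graded complex is of type $c$ if its homology in each rank $n\geq1$ vanishes in degrees less than $2n+c$.

The homology of $\Barc^2\bN$ is a divided power algebra on a class of rank $1$ and degree $2$. The map $\Barc^2\bR\arr\Barc^2\bN$ is an isomorphism in this bidegree. So it is an isomorphism in rank $n$ and degree $2n$ for all $n$, and its cofibre $X$ is of type $2$. The bar construction commutes with pushouts of $E_\infty$-algebras, so the part of $\Barc^2\bH$ of positive rank is $X\otimes_{\Barc^2\bR}\z$. The bar filtration shows that this is of type $2$.

Now let $\mathbf{A}$ be an augmented algebra with $\mathbf{A}_0=\z$, and suppose that $\Barc\,\mathbf{A}$ is of type $c+1$ with $c\ge0$. We show by induction on the rank that $\mathbf{A}$ is of type $c$. The cofibre of $\mathbf{A}_n[1]\arr(\Barc\,\mathbf{A})_n$ is built from the complexes $\mathbf{A}_{n_1}\otimes\dots\otimes\mathbf{A}_{n_j}[j]$ with $j\ge2$ and $0<n_i<n$. These have no homology in degrees less than $2n+c+2$. So $H_d(\mathbf{A}_n)=0$ for $d<2n+c$.

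Apply this first to $\Barc\,\bH$ and then to $\bH$.
\end{proof}

Build the $\bR$-module $\bN$ by attaching free modules one rank at a time. This gives a filtration $\bR=\bN^{(0)}\arr\bN^{(1)}\arr\cdots$ with $\bN^{(p)}/\bN^{(p-1)}\simeq\bH_p\otimes\bR$. Here $\bH_1=\bI[1]$, where $\bI$ is the reduced chain complex of $\GL_1$. The first attaching map is the product $\mu:\bI\otimes\bR\arr\bR$.

Let $A=\z$ or $\Fl$. Put $V=F^\ast\otimes A$, $K_\ast=K_\ast^M(F)\otimes A$, $\St=\ker(V\otimes V\arr K_2)$ and $\Omega=H_4(\bH_2)\otimes A$. For $A=\Fl$ this agrees with our earlier notation. Put
\[
M_n(A)=H_{n+1}(\GL_n,\GL_{n-1};A),
\]
and let $M_n^\dec(A)\se M_n(A)$ be the image of $H_{n+1}(\bI\otimes\bM_{n-1}\otimes A)$. The image of the boundary map $\partial:M_n(\z)\arr H_n(\GL_{n-1})$ is $N_n(F)$.

For a rank-graded complex $X$ put $\pi_eX=\bigoplus_nH_{n+e}(X_n\otimes A)$. Suslin's theorem says that $\pi_e\bM=0$ for $e<0$ and $\pi_0\bM=K_\ast$. Finally put $\bQ=(\bN^{(2)}/\bR)/\sigma$. The two-step filtration of $\bQ$ gives an exact sequence
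\begin{equation}\label{les}
\pi_2(\bH_1\otimes\bM)\arr\pi_2\bQ\arr\Omega\otimes K_\ast\arr V\otimes K_\ast\arr\pi_1\bQ .
\end{equation}
Its maps commute, up to sign, with multiplication by $V$, since they come from maps of $\bR$-modules.

\begin{prp}\label{gen}
The image of $\Omega\arr V\otimes V$ is $\St$, and the connecting map $\rho:\pi_2\bQ\arr\pi_1\bM$ is surjective. So $\rho$ induces surjections
\[
Y_n'=\ker(\Omega\otimes K_{n-2}\arr V\otimes K_{n-1})\longrightarrow M_n(A)/M_n^\dec(A).
\]
They kill $Y'_{n-1}V$ and are compatible with reduction modulo $\ell$.
\end{prp}
\begin{proof}
By Proposition \ref{slope}, $\pi_e(\bH_p\otimes\bM)=0$ for $e<p$. Since $\bN/\sigma=\z$, it follows that $\pi_1(\bN^{(2)}/\sigma)=0$. Hence $\rho$ is surjective and $\pi_1\bQ\arr\pi_0\bM=K_\ast$ is injective. The rest follows from \eqref{les} and the inclusion $VM_{n-1}(A)\se M_n^\dec(A)$.
\end{proof}

For the rest of this section let $A=\z$. For $s=\sum a\otimes b\in\St$ put $\bar s=\sum a\wedge b\in H_2(\GL_1)$. By a {\it relation} of degree $n$ we mean a family $z=(z_0,\dots,z_{n-2})$, with $z_j\in V^{\otimes j}\otimes\St\otimes V^{\otimes(n-2-j)}$, whose sum is zero in $V^{\otimes n}$. Define
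\[
\beta(a_1\otimes\dots\otimes a_j\otimes s\otimes a_{j+1}\otimes\dots\otimes a_{n-2})=a_1\cdots a_{n-2}\,\bar s\in H_n(\GL_{n-1})
\]
and $\beta(z)=\sum\beta(z_j)$. Let $Z_n$ be the kernel of $\sigma:H_n(\bI\otimes\bR_{n-2})\arr H_n(\bI\otimes\bR_{n-1})$. The K\"unneth theorem and homology stability give
\begin{equation}\label{Zn}
Z_n=\ker\big(V\otimes H_{n-1}(\GL_{n-2})\arr V\otimes H_{n-1}(\GL_{n-1})\big).
\end{equation}

\begin{lem}\label{boundary}
Let $u\in\pi_2\bQ$ have rank $n\ge3$, and let $w\in\Omega\otimes V^{\otimes(n-2)}$ lift its image in $Y_n'$. Then there is a relation $z$ such that $z_0$ is the image of $w$. For every such $z$,
\[
\partial\rho(u)\in\pm\beta(z)+\mu(Z_n).
\]
\end{lem}
\begin{proof}
A relation $z$ exists because $w$ vanishes in $V\otimes K_{n-1}$. Let $d$ be the connecting map of the cofibre sequence $\bH_1\otimes\bR\arr\bN^{(2)}/\bR\arr\bH_2\otimes\bR$. If $\omega\in\Omega$ maps to $s\in\St$, then
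\[
d\omega=(s,s')\in H_2(\bI\otimes\bR_1)=(V\otimes V)\oplus H_2(F^\ast)
\]
for some $s'$, and $\mu(d\omega)=0$. Applying the determinant gives $s'=-\bar s$. In particular
\begin{equation}\label{stein}
\mu(s)=\sigma\bar s\quad\text{in }H_2(\GL_2).
\end{equation}

Regard $w$ as a homology class of $\bH_2\otimes\bR$, and write $z_0=\sum s_i\otimes y_i$. Then $dw$ is the image of $z_0$ in $V\otimes H_{n-1}(\GL_{n-1})$ minus $\sum\bar s_i\otimes\sigma y_i$. Substitute $z_0=-\sum_{j\ge1}z_j$ and use \eqref{stein}. We get $dw=-\sigma u''$, where
\[
u''=\sum_i\bar s_i\otimes y_i+\sum_{j\ge1}(1\otimes\beta)(z_j)\in H_n(\bI\otimes\bR_{n-2}),\qquad\mu(u'')=\beta(z).
\]

Represent $u$ in the cone of $\sigma$ by a pair $(x,x')$ of chains of $\bN^{(2)}/\bR$, where $x'$ is a cycle and the boundary of $x$ is $\sigma x'$. After changing the pair by a boundary, we may assume that in $\bH_2\otimes\bR$ the chain $x'$ maps to zero and $x$ maps to a cycle representing $w$. Then $x'$ defines a class $u'\in H_n(\bI\otimes\bR_{n-2})$ with $\sigma u'=\pm dw$ and $\partial\rho(u)=\pm\mu(u')$. Thus $u'\in\pm u''+Z_n$.
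\end{proof}

For $a\in F^\ast$ let $D_a:H_i(\GL_m)\arr H_{i+1}(\GL_m)$ be the product with $a\in H_1(F^\ast)$ under scalar multiplication $F^\ast\times\GL_m\arr\GL_m$. This is a graded derivation and it is additive in $a$. Moreover $D_a\sigma=a$, $D_ab=a\wedge b$ and $D_aD_b=-D_bD_a$. The idea of bounding the kernel with these operators is due to Mirzaii \cite{mir08}, \cite{mir22}. The map $\nu_n$ below is, up to sign, Suslin's formula for the Hurewicz image of a symbol \cite[Sec.~4]{sus85}.

\begin{prp}\label{exponent}
There are a positive integer $e_n$, all of whose prime factors are less than $n$, and a homomorphism $r_n:H_n(\GL_n)\arr H_n(\GL_{n-1})$ such that $r_n\circ\sigma=e_n$. In particular $e_nN_n(F)=0$.
\end{prp}
\begin{proof}
For $n\le2$ take $e_n=1$, using the determinant if $n=2$. Define maps $\nu_n:V^{\otimes n}\arr H_n(\GL_n)$ and $\chi_n:V^{\otimes n}\arr H_n(\GL_{n-1})$ by $\nu_1(a)=a$, $\chi_1=0$ and
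\begin{align*}
\nu_{m+1}(a\otimes x)&=\sigma D_a\nu_m(x)-m\,a\,\nu_m(x),\\
\chi_{m+1}(a\otimes x)&=D_a\nu_m(x)-m\,a\,\chi_m(x).
\end{align*}
By induction, $\nu_n-\sigma\chi_n$ sends $a_1\otimes\dots\otimes a_n$ to $(-1)^{n-1}(n-1)!\,a_1\cdots a_n$. We have $\chi_2(a\otimes b)=a\wedge b$. For $m\geq1$ and $y=\nu_m(x)$, the element $\chi_{m+2}(a\otimes b\otimes x)$ equals
\[
\sigma D_aD_by-m(a\wedge b)y+m(bD_ay-aD_by)+m(m+1)\,ab\,\chi_m(x).
\]
This is antisymmetric in $a$ and $b$. By induction $\chi_n$ and $\nu_n$ are antisymmetric in all variables.

By \eqref{stein}, $\nu_2$ vanishes on $\St$. So on $V^{\otimes(n-2)}\otimes\St$ we have $\nu_n=0$ and $\chi_n=(-1)^n(n-1)!\,\beta$. By antisymmetry the same equalities hold for every position of $\St$. Hence $\nu_n$ factors through $K_n^M(F)$, and $(n-1)!\,\beta(z)=\pm\chi_n(\sum z_j)=0$ for every relation $z$.

Let $n\ge3$. By induction and \eqref{Zn}, $e_{n-1}Z_n=0$. So Proposition \ref{gen} and Lemma \ref{boundary} show that $e=(n-1)!\,e_{n-1}$ kills $N_n(F)$. Let $x\in H_n(\GL_n)$ have image $\bar x$ in $K_n^M(F)$. By \eqref{suslin} we can write $(n-1)!\,x+(-1)^n\nu_n(\bar x)=\sigma y$. The element $r_n(x)=ey$ does not depend on the choice of $y$, and we may take $e_n=(n-1)!\,e$.
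\end{proof}

Each tensor in \eqref{three}, taken with integral coefficients, has an obvious expression in $\St\otimes V$ and another in $V\otimes\St$. So it defines a relation of degree $3$.

\begin{lem}\label{lift}
The map $\beta$ vanishes on these relations.
\end{lem}
\begin{proof}
On the relation defined by $\sum a\otimes b\otimes c$, the value of $\beta$ is $\sum\big((a\wedge b)c-a(b\wedge c)\big)$. For $c\ast s$ the terms cancel in pairs. For $a\otimes(-a)\otimes a$ we get $2a\cdot(a\wedge(-1))=0$. Since $x\wedge(-x)$ is killed by $2$, the third tensor gives
\[
(x\wedge(-x))\cdot(1-x)-(-x)\cdot(x\wedge(1-x))=D_x\big((-x)\cdot(1-x)\big).
\]

Let $R=F[i]$ with $i^2=x$, acting on itself, so that $R^\ast\se\GL_2(F)$. Then $\det i=-x$ and $\det(1-i)=1-x$. For any commutative ring, the image of a symbol $\{a,b\}\in K_2(R)$ in the stable group $H_2(\GL(R))$ is $\pm(a\wedge b-a\cdot b)$. So $i\wedge(1-i)=i\cdot(1-i)$ in $H_2(\GL(R))$. Restricting scalars to $F$ and using $H_2(\GL_2)=H_2(\GL)$, we get $i\wedge(1-i)=(-x)\cdot(1-x)$ in $H_2(\GL_2)$. Therefore
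\[
D_x\big((-x)\cdot(1-x)\big)=i^2\wedge i\wedge(1-i)=0 .\qedhere
\]
\end{proof}

\section{The injectivity theorem}\label{sec-inj}

Let $L_n\se M_n(\z)$ be the image of $H_{n+1}(\GL_n)$, so that $M_n(\z)/L_n\simeq N_n(F)$. Let $\bar L_n$ be its image in $M_n(\Fl)$. If $\zeta\in F$, let $\tau\in H_2(\GL_1,\Fl)$ be a class with integral Bockstein $\zeta$. In characteristic $\ell$ put $\tau=0$. By the K\"unneth theorem
\begin{equation}\label{dec}
M_n^\dec(\Fl)=V\cdot M_{n-1}(\Fl)+H_2(\GL_1,\Fl)\cdot k_{n-1}.
\end{equation}
For $A=\Fl$ the map $Y_n'\arr Y_n$ is surjective with kernel $Y_2'\otimes k_{n-2}$. So for $n\ge3$, Proposition \ref{gen} gives a surjection
\begin{equation}\label{surj}
Y_n/Y_{n-1}V\longrightarrow M_n(\Fl)/M_n^\dec(\Fl).
\end{equation}

\begin{prp}\label{bott}
If $F$ is $\ell$-split, then $M_n(\Fl)=\bar L_n+\tau\cdot k_{n-1}$ for all $n\ge1$.
\end{prp}
\begin{proof}
For $n\le2$ we have $L_n=M_n(\z)$, and the Bockstein map identifies $M_n(\Fl)/\bar L_n$ with the $\ell$-torsion of $K_n^M(F)$. This torsion is $\{\zeta\}K_{n-1}^M(F)$ if $\zeta\in F$, and it is zero in characteristic $\ell$ \cite{sus87}. This proves the claim for $n\le 2$.

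Let $n\ge3$. The group $k_{n-1}$ is generated by products of elements of $F^\ast$, and $F^\ast\cdot L_{m}\se L_{m+1}$ for all $m$. So by induction and \eqref{dec}, $M_n^\dec(\Fl)\se\bar L_n+\tau k_{n-1}$. For $n\ge4$ we conclude by \eqref{surj} and Corollary \ref{Y}(i).

For $n=3$, the same corollary shows that $M_3(\Fl)/M_3^\dec(\Fl)$ is spanned by the images of the tensors \eqref{three}. Each of these is the reduction of an integral relation $z$. Lift $z_0$ to $Y_3'$, and then to an integral class $u\in\pi_2\bQ$. We have $Z_3=0$, since $e_2=1$. So $\partial\rho(u)=0$ by Lemmas \ref{boundary} and \ref{lift}, that is, $\rho(u)\in L_3$.
\end{proof}

\begin{thm}\label{main}
Let $F$ be an infinite field and let $n\ge1$.
\par{\rm(i)} $H_n(\GL_{n-1},A)\arr H_n(\GL_n,A)$ is injective for every field $A$.
\par{\rm(ii)} If $F$ contains an algebraically closed field, then $H_n(\GL_{n-1})\arr H_n(\GL_n)$ is injective.
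\par{\rm(iii)} The conclusion of {\rm(ii)} also holds if $F$ is real closed.
\end{thm}
\begin{proof}
(i) We may assume that $A$ is a prime field. Suppose that $A=\q$, or that $A=\Fl$ with $\ell\ge n$. Then the claim follows from Proposition \ref{exponent}, the universal coefficient theorem and the isomorphism $H_{n-1}(\GL_{n-1})\simeq H_{n-1}(\GL_n)$.

Let $A=\Fl$ with $\ell<n$. We must show that $H_{n+1}(\GL_n,\Fl)\arr M_n(\Fl)$ is surjective. If $F$ is $\ell$-split, which is always so for $\ell=2$, this follows from Proposition \ref{bott}. Otherwise $n>\ell\ge3$. Then $M_n(\Fl)=M_n^\dec(\Fl)$ by \eqref{surj} and Corollary \ref{Y}(ii). Surjectivity follows from \eqref{dec} by induction on $n$.

(ii) By Proposition \ref{exponent} the group $N_n(F)$ has finite exponent. So it is enough to show that $M_n(\z)=L_n+\ell M_n(\z)$ for every prime $\ell$. The field $F$ is $\ell$-split. Let $m\in M_n(\z)$. By Proposition \ref{bott}, after subtracting an element of $L_n$ we may assume that the reduction of $m$ is $\tau y$ with $y\in k_{n-1}$.

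In characteristic $\ell$ this reduction is zero. Otherwise its integral Bockstein is $\{\zeta\}y\in K_n^M(F)$, and this vanishes because $m$ is integral. Then $y\in J_{n-1}(F)$, so $y=0$ by Lemma \ref{Jzero}. In both cases $m\in\ell M_n(\z)$.

(iii) For $\ell=2$, the group $k_m(F)$ is generated by $\{-1\}^m$, and $\{-1\}^{m+1}\ne0$. So $J_\ast(F)=0$ and we argue as in (ii). For $\ell$ odd we have $F^\ast=F^{\ast\ell}$. Then $M_n(\Fl)=0$ for $n\ge3$ by \eqref{dec} and \eqref{surj}, so $M_n(\z)=\ell M_n(\z)$.
\end{proof}

\begin{cor}
If $F$ contains an algebraically closed field or is real closed, then for all $n\geq1$ we have the exact sequence
\[
0\arr H_n(\GL_{n-1}(F),\z)\arr H_n(\GL_n(F),\z)\arr K_n^M(F)\arr0 .
\]
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with \eqref{suslin}.
\end{proof}

\section{Fourth homology of $\GL_3$}\label{sec-counter}

In this section $\ell=3$, and all fields have characteristic zero and contain $\zeta$. We identify $\mu_3$ with $\z/3$ and $k_m(E)$ with $H^m(E,\z/3)$. Let $\Theta_m(E)\se k_m(E)$ be the sum, over $s\ge1$, of the images of the connecting maps
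\[
H^{m-1}(E,\z/3^s(m+1))\arr H^m(E,\z/3(m+1)).
\]
This group contains the image of the torsion subgroup of $H^m(E,\z(m+1))$. Residue maps send $\Theta_3$ into $\Theta_2$.

\begin{prp}\label{obstruction}
If $N_4(F)$ has no element of order $3$, then
\begin{equation}\label{incl}
J_3(F)\se k_1(F)J_2(F)+\Theta_3(F).
\end{equation}
\end{prp}
\begin{proof}
Pull back the universal motivic Chern classes $c_j$ (see \cite{push}) to the simplicial scheme $B\GL_4(F)\times\operatorname{Spec}F$. Let $u$ be a polynomial of weight $j$ in these classes, and let $z\in H_d(\GL_4,A)$ with $A=\z$ or $\z/3$. Then we have the slant product $u/z\in H^{2j-d}(F,A(j))$. It is zero if $d<j$.

{\bf Step 1.} {\it Every $y\in J_3(F)$ is the reduction of $c_4/z$ for some $z\in H_5(\GL_4)$.}
Lift $y$ to a sum $\tilde y\in H_3(\GL_3)$ of products $a_1a_2a_3$. Since $\{\zeta\}y=0$, we have $\zeta\cdot\tilde y=\sigma x$ for some $x\in H_4(\GL_3)$. Then $3x\in N_4(F)$, so $3x$ has finite order $m$ prime to $3$. Replacing $\tilde y$ and $x$ by $m^2\tilde y$ and $m^2x$, we may assume that $3x=0$. So $x$ is the Bockstein of some $x'\in H_5(\GL_3,\z/3)$.

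The class $\tau\tilde y-\sigma x'$ has zero Bockstein, so it is the reduction of an integral class $z$. The class $c_4$ vanishes on $\GL_3$. On the diagonal torus it is the product of the four first Chern classes. Hence, modulo $3$, we have $c_4/z=c_4/(\tau\tilde y)=\pm y$.

{\bf Step 2.} {\it For $z\in H_5(\GL_4)$, the reduction of $c_4/z$ lies in the right-hand side of \eqref{incl}.}
In \'etale cohomology modulo $3$, the splitting principle gives the Wu formula
\[
P^1c_2=c_1^2c_2-2c_2^2-c_1c_3+4c_4
\]
for the first Steenrod power. Restrict to a finite subcomplex $Z\se B\GL_4(F)$ which carries $z$. The cohomology of $Z\times\operatorname{Spec}F$ is $H^\ast(Z,\z/3)\otimes H^\ast(F,\z/3)$. The class $c_2$ has total degree $4$. So by the Cartan formula, the component of $P^1c_2$ in $H^5(Z)\otimes H^3(F)$ is obtained by applying $P^1$ to classes in $H^1(Z)$. It is therefore zero. Thus, modulo $3$,
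\[
c_4/z=(c_1c_3+2c_2^2-c_1^2c_2)/z .
\]

Each monomial on the right is a product $uv$, where $u$ and $v$ have positive weights $i$ and $j$ with $i+j=4$. By the K\"unneth theorem, the image of $z$ under the diagonal map is a sum of products $z'\times z''$ of integral classes plus a torsion class. So, up to torsion, $(uv)/z$ is a sum of terms $\pm(u/z')(v/z'')$.

Such a term is zero unless the degrees of $z'$ and $z''$ are $(i,j+1)$ or $(i+1,j)$. By \eqref{J} its reduction then lies in $k_iJ_{j-1}$ or in $J_{i-1}k_j$. Both groups are contained in $k_1J_2$.
\end{proof}

For a field $E$, let $J^0(E)$ be the sum of the groups $\cores_{E'/E}(J_1(E')k_1(E'))$ over all finite extensions $E'/E$. For a subfield $B\se E$ put
\[
\Dec(E/B)=\operatorname{im}k_2(B)+J^0(E)+\Theta_2(E)\se k_2(E).
\]
By the double coset formula these groups are compatible with field extensions.

\begin{lem}\label{residue}
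Let $F_0=B(t_1,\dots,t_r)$, and suppose that $F=F_0(t)$ satisfies \eqref{incl}. Then $J_2(E)\se\Dec(E/B)$ for every finite extension $E/F_0$.
\end{lem}
\begin{proof}
Let $L$ be a field, let $Q\in L[t]$ be monic irreducible, and let $\theta\in L_Q$ be the class of $t$. For $b\in J_m(L_Q)$, consider the element
\begin{equation}\label{cores}
\cores_{L_Q(t)/L(t)}\big((t-\theta)\,b\big)\in J_{m+1}(L(t)).
\end{equation}
It has residue $b$ at $Q$ and no other residue on the affine line. So \eqref{milnor} gives $J_2(L(t))=J_2(L)+J^0(L(t))$. By induction on the number of variables,
\[
J_2(F)\se\operatorname{im}k_2(B)+J^0(F).
\]

Write $E=F_0[t]/(P)$. We claim that $\partial_P(k_1(F)J_2(F))\se\Dec(E/B)$. For products with classes from $k_2(B)$ this is clear. The remaining products have the form $\cores_{F'/F}(b\,(f)(g))$ with $b\in J_1(F')$. The residue of such an element is the sum of the corestrictions of the residues of $b\,(f)(g)$ at the places over $P$. Since $J_0=0$, the class $b$ is unramified at these places, and its reduction $\bar b$ lies in $J_1$. So these residues are $\pm\bar b\,\partial((f)(g))$, which proves the claim.

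Now \eqref{incl} gives $\partial_PJ_3(F)\se\Dec(E/B)$. By \eqref{cores}, $\partial_PJ_3(F)=J_2(E)$.
\end{proof}

It remains to find a field $E$ with $J_2(E)\not\se\Dec(E/B)$. We use a coflasque lattice, in the sense of \cite{cts}. For the cohomology of local fields we refer to \cite[Ch.~VII]{nsw}.

Let $B=\q_3(\zeta)$. The group $B^\ast/B^{\ast3}$ has rank $4$. So there is a Galois extension $B_1/B$ with group $G=(\z/3)^2$ which does not contain $\mu_9$. Let $X$ be the kernel of a surjection from $\z[G]^2$ onto the augmentation ideal of $\z[G]$. It is a lattice of rank $10$, and $\hat H^i(H,X)=\hat H^{i-2}(H,\z)$ for all subgroups $H\se G$. Therefore
\begin{equation}\label{lattice}
H^1(H,X)=0\ \text{ for all }H\se G,\qquad\hat H^{-1}(G,X)=H_2(G)=\z/3 .
\end{equation}
Let $T$ be the torus over $B$ with character lattice $X$. Put $E=B(T)$ and $\bar E=\bar B(T)$.

\begin{prp}\label{torus}
$J_2(E)\not\se\Dec(E/B)$.
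\end{prp}
\begin{proof}
Characters are functions on $T$, so there is an inclusion $\iota:X\arr\bar E^\ast$. The quotient of $\bar E^\ast/\bar B^\ast$ by $X$ is the divisor group of $T_{\bar B}$, which is a permutation module. By \eqref{lattice} the extension splits:
\begin{equation}\label{split}
\bar E^\ast/\bar B^\ast\simeq X\oplus\operatorname{Div}(T_{\bar B}).
\end{equation}
Let $p:\bar E^\ast\arr X$ be the resulting equivariant projection. It kills $\bar B^\ast$, and $p\iota=\mathrm{id}$.

{\bf Step 1.} {\it Every element of $\Dec(E/B)$ is a sum of a class from $k_2(B)$ and of classes
\begin{equation}\label{elem}
\cores_{B'(T)/E}\big(b\,(f)\big),\qquad[B':B]<\infty,\ b\in k_1(B'),\ f\in B'(T)^\ast.
\end{equation}}
Let $E'/E$ be finite, and let $B'$ be the algebraic closure of $B$ in $E'$. By Lemma \ref{Jzero}, $J_1(E')$ vanishes over $E'\bar B$, so it comes from $k_1(B')$. The projection formula now gives the claim for $J^0(E)$.

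For $\Theta_2(E)$, let $v\in H^1(E,\z/3^s(3))$. Its restriction to $\bar E$ is a Galois invariant element of $(\bar E^\ast/\bar B^\ast)\otimes\z/3^s(2)$. We claim that this element is a sum of traces of elements $f\otimes\omega$, where $f\in\bar E^\ast/\bar B^\ast$ and $\omega\in\z/3^s(2)$ are both invariant over some $B'$. On the permutation summand of \eqref{split} this is clear. On the summand $X$ we use that $H^0(B_1,\z/3^s(2))=\z/3$, and that $(X/3)^G=X^G/3$ by \eqref{lattice}.

By Hilbert's Theorem 90, each such $f$ is represented by an element of $B'(T)^\ast$. So $v$ is a sum of classes $\cores(\omega\cup(f))$ and a class from $B$. The connecting map sends $\cores(\omega\cup(f))$ to a class of the form \eqref{elem}.

{\bf Step 2.} {\it Construction of a functional.}
By \eqref{lattice}, the Bockstein map $\alpha:H^1(B,X/3)\arr H^2(B,X)$ is an isomorphism onto the $3$-torsion subgroup. By the Tate--Nakayama theorem,
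\[
H^1(B,X\otimes\bar B^\ast)\simeq\hat H^{-1}(G,X)=\z/3 .
\]
So the Kummer sequence gives a surjection
\[
\eta:H^1(B,X/3)=H^1(B,X\otimes\mu_3)\arr H^1(B,X\otimes\bar B^\ast)=\z/3 .
\]
For $B'/B$ finite, $b\in H^1(B',\mu_3)$ and $\lambda\in H^0(B',X)$ we have
\begin{equation}\label{h90}
\eta\big(\cores_{B'/B}(b\cup\lambda)\big)=0,
\end{equation}
because $H^1(B',\bar B^\ast)=0$.

The kernel of $k_2(E)\arr k_2(\bar E)$ is the $3$-torsion of the relative Brauer group $H^2(B,\bar E^\ast)$. By Step 1 it contains $\Dec(E/B)$. On this kernel define $\Phi=\eta\,\alpha^{-1}p_\ast$. The map $p_\ast$ kills the classes from $B$. It sends the class \eqref{elem}, which is the corestriction of a cyclic algebra, to $\pm\alpha(\cores_{B'/B}(b\cup p(f)))$. So by \eqref{h90}, $\Phi$ vanishes on $\Dec(E/B)$.

{\bf Step 3.} {\it $\Phi$ does not vanish on $J_2(E)$.}
Choose $x\in H^1(B,X/3)$ with $\eta(x)\ne0$. The obstruction to lifting $x$ to $H^1(B,X\otimes\z_3(2))$ lies in $H^2(B,X\otimes\z_3(2))$. Since $B$ has cohomological dimension $2$, this obstruction is the corestriction of a class in $H^2(B_1,X\otimes\z_3(2))$. By local duality the last group is $X/3$. It is killed by $3$, so each of its elements is the obstruction class of some $x'\in H^1(B_1,X/3)$. By \eqref{h90}, $\eta(\cores\,x')=0$. Replacing $x$ by $x-\cores\,x'$, we may therefore assume that $x$ lifts to $H^1(B,X\otimes\z_3(2))$. Let $x_s$ be the reduction of such a lift modulo $3^s$.

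Let $\xi_s\in H^1(E,\operatorname{Hom}(X,\mu_{3^s}))$ be the Kummer class of the generic point of $T$. Put
\[
w_s=x_s\cup\xi_s\in H^2(E,\z/3^s(3)).
\]
Cup products are compatible with connecting maps, so $w_1=\pm\iota_\ast\alpha(x)$ in the Brauer group of $E$. Hence $\Phi(w_1)=\pm\eta(x)\ne0$.

Let $b_s\in K_3^M(E)$ be the motivic Bockstein of $w_s$, so that $b_1=3^{s-1}b_s$. Over $B_1(T)$, the class $w_s$ is a sum of products of classes in $H^1(B_1,\z/3^s(2))$ with classes of characters. So the restriction of $b_s$ to $B_1(T)$ is a sum of multiples of $3$-primary torsion elements of $K_2(B_1)$. The torsion subgroup of $K_2(B_1)$ is isomorphic to the group of roots of unity in $B_1$ \cite{mer83}. So this restriction is killed by $3$, and taking norms gives $27b_s=0$. Therefore $b_1=27b_4=0$, that is, $w_1\in J_2(E)$.
\end{proof}

\begin{thm}\label{counter}
Let $F=\q_3(\sqrt{-3})(t_1,\dots,t_{11})$, or let $F=\q(\sqrt{-3})(t_1,\dots,t_r)$ with $r$ sufficiently large. Then the kernel of $H_4(\GL_3(F),\z)\arr H_4(\GL_4(F),\z)$ contains an element of order $3$.
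\end{thm}
\begin{proof}
The field $E$ of Proposition \ref{torus} is a finite extension of $B(t_1,\dots,t_{10})$. So by Lemma \ref{residue}, the inclusion \eqref{incl} fails for $B(t_1,\dots,t_{11})$. Proposition \ref{obstruction} gives the first case.

For the second case, take $w\in J_2(E)$ outside $\Dec(E/B)$. It comes from $J_2(E_0)$ for some finitely generated subfield $E_0\se E$ containing $\zeta$. The group $\Dec(E_0/\q(\zeta))$ maps into $\Dec(E/B)$, so $J_2(E_0)\not\se\Dec(E_0/\q(\zeta))$. The field $E$ has infinite transcendence degree over $\q$. By enlarging $E_0$ we can therefore make it a finite extension of $\q(\zeta)(t_1,\dots,t_{r-1})$, for any sufficiently large $r$. Now apply Lemma \ref{residue} and Proposition \ref{obstruction} again.
\end{proof}

\end{document}
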